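\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\Dec}{\mathrm{Pl\text{-}CSP}}
\newcommand{\Cnt}{\mathrm{Pl\text{-}\#CSP}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\SP}{\#\mathrm{P}}

\begin{document}

\title{Quantum automorphisms and planar constraint satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{68Q17 (Primary); 20G42, 20F10, 05C10 (Secondary)}
\keywords{planar constraint satisfaction, counting complexity, dichotomy, quantum automorphisms, word problem}

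\begin{abstract}
We show that planar constraint satisfaction problems admit no effective complexity classification. Already on a domain with $20$ elements, it is undecidable whether a set of relations has a tractable planar counting problem, unless $\FP=\SP$. The same holds for the decision problem, unless $\PP=\NP$. The algorithms in the tractable cases come from quantum automorphisms built out of disjoint permutations. We also show that every problem in $\NP$ is equivalent to a planar decision problem, so the Feder--Vardi dichotomy fails for planar instances, unless $\PP=\NP$.
\end{abstract}

\maketitle

\section*{Introduction}

A finite set of relations on a finite domain defines two problems: to decide whether a system of constraints has a solution, and to count the solutions. By Bulatov and Zhuk \cite{Bul17,Zhuk}, the first is in $\PP$ or $\NP$-complete, as conjectured by Feder and Vardi \cite{FV}. By Bulatov and by Dyer and Richerby \cite{Bul13,DR}, the second is in $\FP$ or $\SP$-complete. In both cases an algorithm tells which alternative holds. On planar instances more problems become tractable, and one would like to know which ones. The answer is known for a domain with two elements, see \cite{DK,KKR} for deciding and \cite{CF} for counting. For larger domains it has remained open, and the work on counting has concentrated on a single symmetric matrix \cite{CM,CMY,MCT}. There, Cai, Maran and Young \cite{CMY} found a barrier to the usual proof technique: whether planar gadgets can separate the elements of the domain depends on the quantum automorphism group, and is undecidable. This does not exclude a classification by other means.

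In this article we use quantum automorphisms to obtain algorithms. If a quantum automorphism exchanges two halves of the domain, planar instances cannot tell the halves apart, and an Ising model on the halves has no external field (Theorem \ref{criterion}). We construct such quantum automorphisms with two tools that also appear in Schmidt's work on folded cube graphs \cite{Sch}. Disjoint permutations can be controlled by projections that need not commute, and the Fourier transform, used earlier in \cite{BBC}, turns the preservation of a parity condition into a relation between these projections. A first example has eight elements (Corollary \ref{example}).

Our main result is that the classification problem has no effective solution: planar tractability is undecidable, both for counting and for deciding. This holds on a domain with $20$ elements (Theorem \ref{main}), and also for relations of arity at most three (Corollary \ref{ternary}). The link between planarity and quantum automorphisms is due to Man\v{c}inska and Roberson \cite{MR}, and to Cai and Young \cite{CY} for general constraints. The groups we use come from the theory of linear system games \cite{Slo}, which was first applied to quantum isomorphism in \cite{AMR}.

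For the decision problem we then show that not even a non-effective dichotomy exists (Theorem \ref{universal}). This last part does not use quantum automorphisms. It combines the restricted dualities of Ne\v{s}et\v{r}il and Ossona de Mendez \cite{NO,Mad} with a grid simulation in the style of \cite{FV}.

\section{Preliminaries}

\subsection{Planar constraint satisfaction problems}

\begin{defn}
A \emph{language} $\Gamma$ on a finite set $D$ is a finite set of relations $R\subseteq D^k$, $k\geq1$. An \emph{instance} consists of a finite set $V$ of variables and a list of constraints $R(v_1,\dots,v_k)$ with $R\in\Gamma$ and $v_l\in V$, where variables may be repeated. A \emph{solution} is a map $V\to D$ satisfying all constraints. The \emph{incidence graph} joins each constraint to its arguments, with one edge for each argument. A \emph{planar instance} is an instance together with a plane embedding of the incidence graph in which the edges at each constraint appear counterclockwise in the order of the arguments.
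\end{defn}

We write $\Dec(\Gamma)$ for the problem of deciding whether a planar instance has a solution, and $\Cnt(\Gamma)$ for the problem of counting its solutions. The condition on the order is the one of \cite{CF,CY}. It makes no difference if all relations have arity at most two, or if $\Gamma$ is closed under permuting coordinates.

We need the following known results. Completeness for $\SP$ refers to polynomial time Turing reductions.

\begin{thm}\label{known}~
\begin{itemize}
\item[(i)] \cite{Fis,Kas} For a planar multigraph $M$, the polynomial $\sum_\sigma\lambda^{\mathrm{cut}(\sigma)}$ can be computed in polynomial time. Here $\sigma$ runs over the maps $V(M)\to\{0,1\}$ and $\mathrm{cut}(\sigma)$ is the number of edges whose ends get different values.
\item[(ii)] \cite{Lic} $3$-SAT is $\NP$-complete for formulas with a planar incidence graph.
\item[(iii)] \cite{Vad} Counting the vertex covers of a planar graph is $\SP$-complete.
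\end{itemize}
\end{thm}

\subsection{Quantum automorphisms of languages}

A \emph{magic unitary} on $D$ is a matrix $u=(u_{de})_{d,e\in D}$ of projections in a non-zero unital $C^*$-algebra such that each row and each column sums to $1$. Distinct entries in a row or column are then orthogonal.

\begin{defn}
A function $T:D^k\to\C$ is \emph{$u$-invariant} if
\begin{align}\label{inv}
\sum_{e_1,\dots,e_k\in D}T(e_1,\dots,e_k)\,u_{d_1e_1}\cdots u_{d_ke_k}=T(d_1,\dots,d_k)\,1
\end{align}
for all $d_1,\dots,d_k\in D$. We call $u$ a \emph{quantum automorphism} of $\Gamma$ if the indicator function of each $R\in\Gamma$ is $u$-invariant.
\end{defn}

For the edge relation of a graph, this says that $u$ commutes with the adjacency matrix. The next lemma is the easy direction of the results in \cite{MR,CY}. We include a proof.

\begin{lem}\label{planar}
Let $u$ be a quantum automorphism of $\Gamma$, and let $v$ be a variable of a connected planar instance. Let $f(d)$ be the number of solutions with $v\mapsto d$. Then $f$ is $u$-invariant.
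\end{lem}

\begin{proof}
The equality function of each arity $k\geq 1$ is invariant, because $\sum_eu_{d_1e}\cdots u_{d_ke}$ is $1$ if $d_1=\dots=d_k$ and $0$ otherwise. Tensor products of invariant functions are invariant. If $T$ is invariant, so is the contraction $\sum_dT(\dots,d,d,\dots)$ of two consecutive arguments, since $\sum_du_{de}u_{de'}=\delta_{ee'}$.

Invariance is also preserved by cyclic rotation of the arguments. Indeed, multiply \eqref{inv} from the left by $u_{d_1c}$ and sum over $d_1$. This gives
\[
\sum_{e_2,\dots,e_k}T(c,e_2,\dots,e_k)\,u_{d_2e_2}\cdots u_{d_ke_k}=\sum_{d_1}T(d_1,d_2,\dots,d_k)\,u_{d_1c}.
\]
Now multiply from the right by $u_{dc}$ and sum over $c$. The right hand side becomes $T(d,d_2,\dots,d_k)1$, as required.

Attach a dangling edge to $v$. Put the indicator function of its relation on each constraint and an equality function on each variable, with the arguments read counterclockwise. Then $f$ is obtained by multiplying these functions and summing over the values on all edges except the dangling one. Contract the edges of a spanning tree one at a time. Each step consists of rotations, a tensor product and a contraction of consecutive arguments, and it keeps the counterclockwise order. We are left with one vertex carrying an invariant function, the dangling edge and some loops.

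The loops do not cross. Choose a loop and a side of it which avoids the dangling edge and contains as few edge ends as possible. This side contains none, so the two ends of the loop are consecutive and can be contracted. After removing all loops in this way we obtain $f$.
\end{proof}

\section{A criterion for a planar problem to be tractable}

Throughout this section, $D=D_0\sqcup D_1$ with $|D_0|=|D_1|\geq1$. We call $D_0$ and $D_1$ the \emph{sides}.

\begin{defn}
A language $\Lambda$ is \emph{split} if each of its relations is contained in $D_0^k\cup D_1^k$. We denote its restriction to $D_0$ by $\Lambda_0$. A magic unitary $u$ \emph{exchanges the sides} if $u_{de}=0$ whenever $d$ and $e$ lie on the same side. Finally, we put
\[
N=D^3\setminus(D_0^3\cup D_1^3).
\]
\end{defn}

Thus $N$ is the not-all-equal relation on the sides. The planar not-all-equal problem is tractable by Moret and Valiant \cite{Mor,Val}, but it becomes hard as soon as variables can be fixed. A quantum automorphism prevents this.

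\begin{thm}\label{criterion}
Let $\Lambda$ be a split language and $\Gamma=\Lambda\cup\{N\}$.
\begin{itemize}
\item[(i)] If $\Cnt(\Lambda_0)\in\FP$ and some quantum automorphism of $\Lambda$ exchanges the sides, then $\Cnt(\Gamma)\in\FP$.
\item[(ii)] If some connected planar instance of $\Lambda$ has a solution in $D_0$ and none in $D_1$, then $\Dec(\Gamma)$ is $\NP$-complete and $\Cnt(\Gamma)$ is $\SP$-complete.
\end{itemize}
\end{thm}

\begin{proof}
(i) Take a planar instance of $\Gamma$ with $m$ constraints of type $N$ and delete these constraints. Let $C_1,\dots,C_t$ be the connected components of the rest, including isolated variables. Since $\Lambda$ is split, each solution of $C_j$ lies on one side. Let $z_j(s)$ be the number of its solutions in $D_s$.

Let $u$ exchange the sides, and let $f$ be the function of Lemma \ref{planar} for some variable of $C_j$. The sum $\sum_{d\in D_0}u_{de}$ is $1$ for $e\in D_1$ and $0$ for $e\in D_0$. Hence
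\[
z_j(0)\,1=\sum_{d\in D_0}\sum_{e\in D}f(e)\,u_{de}=\sum_{e\in D_1}f(e)\,1=z_j(1)\,1.
\]
The number of solutions of the instance is therefore $z_1(0)\cdots z_t(0)\cdot a$, where $a$ is the number of ways to assign sides to $C_1,\dots,C_t$ such that all $N$-constraints hold. The numbers $z_j(0)$ can be computed in polynomial time by assumption.

To compute $a$, contract each $C_j$ to a point in the incidence graph. Then replace each $N$-constraint, which is a vertex of degree three, by a triangle on its three neighbours. We get a planar multigraph $M$, possibly with loops. A triangle contributes $2$ to $\mathrm{cut}(\sigma)$ if its constraint holds and $0$ otherwise. So $a$ is the coefficient of $\lambda^{2m}$ in the polynomial of Theorem \ref{known}(i).

(ii) Both problems clearly lie in the stated classes. Let $C$ be the given instance, $z>0$ its number of solutions and $v$ one of its variables. We may draw $C$ with $v$ on the outer face. Below, each occurrence of $\mathbf 0$ stands for the variable $v$ in a new copy of $C$, drawn in a small disc. It is forced to lie in $D_0$. As $N$ is symmetric, the order of its arguments does not matter.

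Given a planar graph $G$, replace each edge $xy$ by $N(x,y,\mathbf 0)$. This constraint holds if and only if $x$ or $y$ lies in $D_1$. The resulting planar instance has $|D_0|^{|V(G)|}z^{|E(G)|}$ solutions for each vertex cover of $G$ and no others. Theorem \ref{known}(iii) gives $\SP$-hardness.

For $\NP$-hardness, read $D_1$ as true and $D_0$ as false. The constraint $N(x,x,x')$ says that $x'$ is the negation of $x$, so we have literals. The constraints
\[
N(\ell_1,\ell_2,y),\qquad N(y,y,y'),\qquad N(y',\ell_3,\mathbf 0)
\]
can be satisfied by new variables $y,y'$ if and only if $\ell_1\vee\ell_2\vee\ell_3$ holds. Up to doubled edges and the copy of $C$, their incidence graph is a tree. Substituting them for the clauses of a planar formula thus keeps planarity, and Theorem \ref{known}(ii) applies.
\end{proof}

\section{Quantum automorphisms from disjoint permutations}

We now define the languages to which the criterion will be applied.

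\begin{defn}
A \emph{signed presentation} $P$ on $n$ letters is a finite set of pairs $(r,b)$, where $r=i_1\dots i_k$ is a non-empty word in the letters $1,\dots,n$ and $b\in\Z_2$. We require that with $(r,b)$ also $(\bar r,b)$ lies in $P$, where $\bar r$ is the reversed word. The \emph{group} $K_P$ of $P$ has generators $x_1,\dots,x_n,J$ and relations
\[
x_i^2=J^2=1,\qquad x_iJ=Jx_i,\qquad x_{i_1}\cdots x_{i_k}=J^b\quad\text{for }(i_1\dots i_k,b)\in P.
\]
\end{defn}

Adding the reversed words does not change the group, since they represent the inverses.

\begin{defn}
Let $D=\{1,\dots,n\}\times\Z_2\times\Z_2$. An element $(i,a,s)$ has \emph{letter} $i$, \emph{bit} $a$ and lies on the side $D_s$. For $r=i_1\dots i_k$ and $b\in\Z_2$ put
\[
R_{r,b}=\big\{\big((i_1,a_1,s),\dots,(i_k,a_k,s)\big)\;\big|\;a_1+\dots+a_k=sb\big\}.
\]
We define $\Lambda_P=\{R_{r,b}\mid(r,b)\in P\}$ and $\Gamma_P=\Lambda_P\cup\{N\}$.
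\end{defn}

The language $\Lambda_P$ is split. Let $\sigma_i$ be the permutation of $D$ which flips the bit of all elements with letter $i$, and let $\rho$ flip the side. The permutations $\sigma_1,\dots,\sigma_n$ have disjoint supports. As in \cite[Section 2]{Sch}, we let arbitrary projections $p_1,\dots,p_n$ control them and put
\begin{align}\label{u}
u=\sum_{i=1}^n\rho\sigma_i\otimes p_i+\rho\otimes\Big(1-\sum_{i=1}^np_i\Big).
\end{align}
In terms of the self-adjoint unitaries $X_i=1-2p_i$, the entries are
\[
u_{(i,a,s),(j,a',s')}=\delta_{ij}\,\delta_{s+1,s'}\,\frac{1+(-1)^{a+a'}X_i}{2}.
\]
So $u$ is a magic unitary which exchanges the sides, whether or not the $X_i$ commute. The Fourier transform tells us when it preserves $\Lambda_P$.

\begin{prop}\label{fourier}
If $X_{i_1}\cdots X_{i_k}=(-1)^b$ for all $(i_1\dots i_k,b)\in P$, then $u$ is a quantum automorphism of $\Lambda_P$.
\end{prop}

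\begin{proof}
Let $\varepsilon_{i,s}$ be the indicator function of $\{i\}\times\Z_2\times\{s\}$, and let $\tau_{i,s}$ be the function with value $(-1)^a$ at $(i,a,s)$ and $0$ elsewhere. From the entries of $u$ we get
\[
\sum_e\varepsilon_{i,s}(e)\,u_{de}=\varepsilon_{i,s+1}(d)\,1,\qquad\sum_e\tau_{i,s}(e)\,u_{de}=\tau_{i,s+1}(d)\,X_i.
\]
For $r=i_1\dots i_k$ write $\varepsilon_{r,s}=\varepsilon_{i_1,s}\otimes\dots\otimes\varepsilon_{i_k,s}$, and define $\tau_{r,s}$ in the same way. The indicator function of $R_{r,b}$ is
\[
T=\frac12\sum_{s\in\Z_2}\big(\varepsilon_{r,s}+(-1)^{sb}\tau_{r,s}\big).
\]
With $d=(d_1,\dots,d_k)$, the left hand side of \eqref{inv} thus equals
\[
\frac12\sum_{s\in\Z_2}\big(\varepsilon_{r,s+1}(d)\,1+(-1)^{sb}\tau_{r,s+1}(d)\,X_{i_1}\cdots X_{i_k}\big).
\]
Inserting $X_{i_1}\cdots X_{i_k}=(-1)^b$ and replacing $s+1$ by $s$, we obtain $T(d)1$.
\end{proof}

\begin{cor}\label{easy}
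If $J\neq1$ in $K_P$, then $\Cnt(\Gamma_P)\in\FP$.
\end{cor}

\begin{proof}
In the left regular representation of $K_P$, the $(-1)$-eigenspace of $J$ is non-zero and invariant. The restrictions $X_i$ of the $x_i$ to this space satisfy the hypothesis of Proposition \ref{fourier}.

It remains to count solutions in $D_0$. Each constraint prescribes the letters of its arguments. If two prescriptions disagree, there is no solution. Otherwise the bits are subject to a homogeneous linear system over $\Z_2$, and each variable occurring in no constraint contributes a factor $2n$. So the count follows from Gaussian elimination, and Theorem \ref{criterion}(i) applies.
\end{proof}

\begin{cor}\label{example}
Let $n=2$ and $P=\{(1212,1),(2121,1)\}$, so that $|D|=8$. Then $\Cnt(\Gamma_P)\in\FP$, although no automorphism of $\Gamma_P$ exchanges the sides and the decision problem for arbitrary instances is $\NP$-complete.
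\end{cor}

\begin{proof}
Two anticommuting Pauli matrices give a representation of $K_P$ with $J\mapsto-1$, so $J\neq1$. The non-planar instance $R_{1212,1}(v,w,v,w)$ has solutions in $D_0$ and none in $D_1$. This rules out an automorphism exchanging the sides. It also gives $\NP$-hardness for arbitrary instances, by the proof of Theorem \ref{criterion}(ii).
\end{proof}

\section{Planar tractability is undecidable}

\subsection{The hard cases}

The following lemma is a form of van Kampen's lemma. Similar pictures are used for linear system games in \cite{Ark,Slo}.

\begin{lem}\label{hard}
If $J=1$ in $K_P$, then $\Dec(\Gamma_P)$ is $\NP$-complete and $\Cnt(\Gamma_P)$ is $\SP$-complete.
\end{lem}

\begin{proof}
Let $F=\Z_2*\dots*\Z_2$ be the free product generated by $x_1,\dots,x_n$. The group $K_P$ is the quotient of $F\times\langle J\rangle$ by the normal closure of the elements $rJ^b$, $(r,b)\in P$, and this set of elements is closed under inverses. Since $J=1$ in $K_P$, there are $(r_l,b_l)\in P$ and words $g_l$ such that $b_1+\dots+b_m=1$ and the word
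\[
W=g_1r_1\bar g_1\;g_2r_2\bar g_2\cdots g_mr_m\bar g_m
\]
is trivial in $F$.

Write $W$ along a horizontal line. It reduces to the empty word by deleting pairs of equal adjacent letters. So we can match its positions by non-crossing arcs below the line, each joining two equal letters. Above the line, join the positions of each $r_l$ to a new vertex $c_l$. Join each position of $g_l$ to the corresponding position of $\bar g_l$ by nested arcs passing over $c_l$.

The arcs combine to disjoint curves, and the letter is constant along each curve. Discard the closed curves. Each remaining curve has both ends at vertices $c_l$, and we place one variable on it. Turn $c_l$ into a constraint with relation $R_{r_l,b_l}$. This is a planar instance in which every variable occurs exactly twice, both times with the same letter.

Some connected component $C$ satisfies $\sum_{c_l\in C}b_l=1$. Setting all bits to $0$ gives a solution of $C$ in $D_0$. For a solution in $D_1$, adding the equations of all constraints of $C$ would give $0=1$. Now apply Theorem \ref{criterion}(ii).
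\end{proof}

\subsection{Encoding the word problem}

There is a torsion-free finitely presented group with undecidable word problem \cite{CoM}. By \cite[Theorem IV.3.1]{LS}, it embeds into a torsion-free finitely presented group generated by two elements of infinite order. We fix such a group
\[
G=\langle g_1,g_2\mid r_1,\dots,r_q\rangle,
\]
with non-empty words $r_l$. Its word problem is again undecidable.

For a word $w$ in $g_1^{\pm1},g_2^{\pm1}$, let $w'$ be the word obtained by the substitution
\[
g_1\mapsto12,\qquad g_1^{-1}\mapsto21,\qquad g_2\mapsto34,\qquad g_2^{-1}\mapsto43.
\]
Let $P_w$ be the signed presentation on five letters consisting of
\[
(r_1',0),\ \dots,\ (r_q',0),\qquad(5\,w'\,5\,\overline{w'},1)
\]
and their reversals. The last pair makes $x_5$ anticommute with $w$, a device that we take from \cite{Slo}.

\begin{lem}\label{word}
We have $J=1$ in $K_{P_w}$ if and only if $w=1$ in $G$.
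\end{lem}

\begin{proof}
The assignment $g_1\mapsto x_1x_2$, $g_2\mapsto x_3x_4$ defines a homomorphism $G\to K_{P_w}$. If $w=1$, the last relation therefore reads $J=x_5^2=1$.

Now let $w\neq1$, so that $w$ has infinite order. Consider
\[
G'=\langle x_1,\dots,x_4\mid x_1^2,\dots,x_4^2,\ r_1',\dots,r_q'\rangle.
\]
This group is obtained from $G$ by amalgamating two infinite dihedral groups along $\langle g_1\rangle=\langle x_1x_2\rangle$ and $\langle g_2\rangle=\langle x_3x_4\rangle$. Hence $G$ embeds into $G'$, and $w$ has infinite order in $G'$. Working on each coset $\langle w\rangle g$ separately, we can choose $\eta:G'\to\{\pm1\}$ with $\eta(wg)=-\eta(g)$ for all $g$.

Let $\pi$ be the left regular representation of $G'$. Put $X_i=\pi(x_i)$ for $i\leq4$, and let $X_5$ be multiplication by $\eta$ on $\ell^2(G')$. Then $X_5^2=1$ and $X_5\pi(w)X_5\pi(w)^{-1}=-1$. This gives a representation of $K_{P_w}$ with $J\mapsto-1$, so $J\neq1$.
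\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
From a word $w$ in the generators of $G$ one can compute a language $\Gamma_w$ on a fixed set with $20$ elements such that the following holds.
\begin{itemize}
\item[(i)] If $w\neq1$, then $\Cnt(\Gamma_w)\in\FP$ and $\Dec(\Gamma_w)\in\PP$.
\item[(ii)] If $w=1$, then $\Cnt(\Gamma_w)$ is $\SP$-complete and $\Dec(\Gamma_w)$ is $\NP$-complete.
\end{itemize}
In particular, unless $\FP=\SP$, the set of languages $\Gamma$ on $20$ elements with $\Cnt(\Gamma)\in\FP$ is undecidable, and not even recursively enumerable. Unless $\PP=\NP$, the same is true for the set of those with $\Dec(\Gamma)\in\PP$.
\end{thm}

\begin{proof}
Take $\Gamma_w=\Gamma_{P_w}$, whose domain has $5\cdot2\cdot2$ elements. Parts (i) and (ii) follow from Lemma \ref{word}, Corollary \ref{easy} and Lemma \ref{hard}.

Under the stated assumptions, an enumeration of either set would yield an enumeration of the words $w\neq1$. The words $w=1$ can be enumerated as well, so the word problem of $G$ would be decidable.
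\end{proof}

Instead of the size of the domain, we can bound the arity. Then the convention on the order of the arguments plays no role.

\begin{cor}\label{ternary}
The last two statements of Theorem \ref{main} also hold for languages on arbitrary finite domains which have arity at most three and are closed under permuting coordinates.
\end{cor}

\begin{proof}
The solution group of a linear system over $\Z_2$ has a generator $x_i$ for each variable and a central generator $J$, all of square one. Variables occurring in a common equation commute, and each equation $\sum_{i\in S}x_i=b$ gives a relation $\prod_{i\in S}x_i=J^b$. By Slofstra \cite{Slo}, it is undecidable whether $J=1$ in this group.

We rewrite the presentation without changing the group. Replace each commutation relation by $x_ix_jy=1$, where $y$ is a new generator with $y^2=1$. In a relation of length greater than three, replace two variables $x_i,x_j$ by a new generator $y$ with $y^2=x_ix_jy=1$, and repeat. The letters of each resulting word commute in the group, so we may add all reorderings of the words.

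We obtain a signed presentation $P$ such that $\Gamma_P$ has arity at most three and is closed under permuting coordinates. Now argue as before, using Corollary \ref{easy} and Lemma \ref{hard}.
\end{proof}

\begin{rem}
On two elements, every counting problem which is hard in general and tractable in the plane is solved by a holographic algorithm with matchgates \cite{CF}. By Theorem \ref{main}, and unless $\FP=\SP$, there is no such statement on $20$ elements for any family of algorithms whose applicability has a finite, mechanically checkable certificate.
\end{rem}

\section{The planar decision problem has no dichotomy}

In this section we prove that every problem in $\NP$ is equivalent to some $\Dec(\Gamma)$. The language will consist of one binary relation and some unary relations. An instance is then a planar digraph whose vertices carry labels. We use the following theorem, proved for graphs in \cite{NO} and for relational structures in \cite{Mad}.

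\begin{thm}\label{dual}
Fix a finite relational signature and a finite set $\mathcal F$ of finite connected structures. Call a structure $\mathcal F$-free if no member of $\mathcal F$ has a homomorphism to it. There is a finite $\mathcal F$-free structure $U$ such that every finite $\mathcal F$-free structure with planar Gaifman graph has a homomorphism to $U$.
\end{thm}

\subsection{Computations on arrays}

An \emph{array} is a finite non-empty set $Y\subseteq\N^2$, closed under decreasing coordinates, whose points have \emph{types} as follows. The origin has type $\mathsf o$. A point $(i,0)$ with $i>0$ has one of the \emph{input types} $0,1,\sharp$. A point $(0,t)$ with $t>0$ has type $\mathsf l$. All other points have type $\mathsf i$. The \emph{input} of $Y$ is the longest prefix in $\{0,1\}^*$ of the word formed by the types of $(1,0),(2,0),\dots$. The \emph{parents} of $(i,t)$ are those of $(i-1,t)$ and $(i,t-1)$ which lie in $\N^2$.

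A \emph{rule} on a finite set $Q$ specifies the allowed values of a point, given its type and the values of its parents. A \emph{run} is a map $Y\to Q$ obeying the rule. The next lemma adapts the simulation in \cite{FV}.

\begin{lem}\label{array}
For every $L\subseteq\{0,1\}^*$ in $\NP$ there are a rule and a polynomially bounded function $p(m)>m$, computable in time polynomial in $m$, with the following property. An array $Y$ with input $x$ has a run if and only if $x\in L$ or $(p(|x|),p(|x|))\notin Y$.
\end{lem}

\begin{proof}
Take a clocked nondeterministic Turing machine for $L$ with tape cells $0,1,2,\dots$ and with the head starting on an end marker in cell $0$. We may assume that on inputs of length $m$ every branch makes exactly $p(m)>m$ steps, and then stays on cell $0$ in an accepting or rejecting state.

The \emph{content} of $(i,t)$ is meant to describe tape cell $i-t$ at time $t$, with a dummy symbol for $i<t$. If the head is there, the content includes the state and the transition chosen for the next step. The value of $(i,t)$ lists the contents of $(i-2,t)$, $(i-1,t)$ and $(i,t)$, with dummy symbols outside $\N^2$. The first two entries are copied from the left parent. For $t>0$, the third is determined by the value of the lower parent, except for the choice of the next transition. In row $0$ it is the initial tape content, and a flag passed to the right turns everything from the first $\sharp$ on into blanks. The rule consists of these conditions and forbids the rejecting state.

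Put $p=p(|x|)$. A branch can first reach the rejecting state only at the point $(p,p)$, and afterwards only at points $(t,t)$ with $t>p$. So any branch restricts to a run if $(p,p)\notin Y$, and an accepting branch always does. Conversely, let $(p,p)\in Y$, so that $Y$ contains $[0,p]^2$. On every branch, the head at time $t\leq p$ is on a cell $h\leq p-t$, so it stays in this square. By induction on $t$, a run describes a branch, and this branch does not reject.
\end{proof}

\subsection{Wheels in planar graphs}

We use two families of unary labels: seven \emph{positions}, indexed by $\Z_7$, and the six types $\mathsf o,0,1,\sharp,\mathsf l,\mathsf i$. In this subsection $X$ is a labelled planar digraph in which no vertex has two positions or two types.

\begin{defn}
A \emph{wheel} in $X$ is a tuple $(v;x_0,\dots,x_5)$, with indices in $\Z_6$, such that $v$ has a type and a position $j$, each $x_k$ has position $j+3^k$, and all $(v,x_k)$ and $(x_k,x_{k+1})$ are arcs. Its \emph{centre} is $v$, its \emph{type} is that of $v$, its \emph{rim} is the cycle $x_0\dots x_5$, and its \emph{spokes} are the arcs $(v,x_k)$. A wheel $(w;y_0,\dots,y_5)$ is its \emph{neighbour in direction $k$} if
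\[
w=x_k,\qquad y_{k+2}=x_{k+1},\qquad y_{k+3}=v,\qquad y_{k+4}=x_{k-1}.
\]
\end{defn}

Since $3$ generates $\Z_7^\times$, the seven vertices of a wheel are distinct. If $c'$ is a neighbour of $c$ in direction $k$, then $c$ is a neighbour of $c'$ in direction $k+3$. We call the directions $0,1,3,4$ right, upper, left and lower.

\begin{lem}\label{wheel}~
\begin{itemize}
\item[(i)] Two wheels with the same centre which agree at two non-consecutive rim indices are equal. In particular, a wheel has at most one neighbour in each direction.
\item[(ii)] Let $A$ be an abelian group and prescribe a value in $A$ for every wheel. Then the arcs of $X$ can be coloured by $A$ such that the value of each wheel is the sum of the colours of its spokes.
\end{itemize}
\end{lem}

\begin{proof}
(i) Suppose that the wheels differ. Take a maximal cyclic interval of indices at which they differ, and let $a,b$ be the indices next to it. The complementary interval from $b$ to $a$ contains two non-consecutive indices, hence at least three indices. We get three paths from $x_a$ to $x_b$: two through the first interval, one in each wheel, and one through the complementary interval. Each has an inner vertex, and they are internally disjoint because different indices have different positions. Joining the centre to one inner vertex of each path gives a subdivision of $K_{3,3}$, a contradiction. A neighbour in direction $k$ has a prescribed centre and prescribed rim vertices at $k+2$ and $k+4$, so it is unique.

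(ii) Wheels with different centres have no common spoke, so we fix a centre $v$ and argue by induction on a non-empty family of wheels with centre $v$. The union of their rims lies in the neighbourhood of $v$. It is therefore outerplanar and has a vertex $x$ of degree two. A wheel of the family containing $x$ also contains both neighbours of $x$, at indices determined by their positions. By (i), there is only one such wheel. Colour the arcs for the other wheels by induction, and then adjust the colour of $(v,x)$.
\end{proof}

We now define the \emph{parents} of a wheel $c$ according to its type.
\begin{itemize}
\item A wheel of type $\mathsf o$ has the empty set of parents.
\item If $c$ has an input type, its parent is its left neighbour, provided that this has type $\mathsf o$ or an input type.
\item If $c$ has type $\mathsf l$, its parent is its lower neighbour, provided that this has type $\mathsf o$ or $\mathsf l$.
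\item If $c$ has type $\mathsf i$, its parents are its left neighbour $a$ and its lower neighbour $b$, provided that $a$ has type $\mathsf l$ or $\mathsf i$, that $b$ has an input type or type $\mathsf i$, and that some wheel $d$ is both the lower neighbour of $a$ and the left neighbour of $b$.
\end{itemize}
If a required neighbour is missing or a proviso fails, we call $c$ an \emph{orphan}. The \emph{active} wheels form the smallest set containing every non-orphan all of whose parents it contains.

\begin{lem}\label{active}
The active wheels form a disjoint union of arrays, with the same types and parents. These arrays can be computed in polynomial time.
\end{lem}

\begin{proof}
In the order in which the wheels become active, we give each an address $(o,i,t)$, where $o$ is a wheel of type $\mathsf o$. We maintain that its type and the addresses of its parents are as for the point $(i,t)$ of an array.

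The wheel $o$ gets $(o,0,0)$. A wheel with one parent gets the next address in row $0$ or column $0$. Let $c$ have type $\mathsf i$, with $a,b,d$ as above. By Lemma \ref{wheel}(i), $d$ is the lower parent of $a$ and the left parent of $b$. So $d$ is active, with some address $(o,i,t)$. Then $a$ and $b$ have the addresses $(o,i,t+1)$ and $(o,i+1,t)$, and $c$ gets $(o,i+1,t+1)$.

Every active wheel not of type $\mathsf o$ is the unique right or upper neighbour of a parent. By induction on $i+t$, different wheels thus have different addresses. Finally, there are at most $|V(X)|^7$ wheels, so the construction takes polynomial time.
\end{proof}

\subsection{Every problem in $\NP$ is a planar problem}

\begin{thm}\label{universal}
For every $L\in\NP$ there is a language $\Gamma$, consisting of one binary relation and some unary relations, such that $\Dec(\Gamma)$ and $L$ are polynomial time Turing equivalent. In particular, if $\PP\neq\NP$, then some $\Dec(\Gamma)$ is neither in $\PP$ nor $\NP$-complete.
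\end{thm}

\begin{proof}
Take $Q$, the rule and $p$ from Lemma \ref{array}, and identify $Q\sqcup\{*\}$ with a cyclic group $A$. Given a colouring of the arcs of a labelled digraph by $A$, the \emph{value} of a wheel is the sum of the colours of its spokes. Call the colouring \emph{good} if
\begin{itemize}
\item[(a)] no vertex has two positions or two types, and
\item[(b)] every non-orphan whose parents all have values in $Q$ has a value in $Q$ obeying the rule.
\end{itemize}

We regard a coloured digraph as a structure with one binary relation $E_\alpha$ for each $\alpha\in A$. A violation of (a) is a single labelled vertex. A violation of (b) is a homomorphic image of at most four coloured wheels, glued together as the definition of parents prescribes. So there is a finite set $\mathcal F$ of connected structures such that the good colourings are exactly the $\mathcal F$-free ones.

Let $U$ be given by Theorem \ref{dual}. Let $\Gamma$ consist of the unary relations of $U$ and the union of its relations $E_\alpha$. If a planar instance $X$ has a good colouring, the coloured digraph maps to $U$, and this map is a solution. Conversely, given a solution, colour each arc by some $\alpha$ such that its image lies in $E_\alpha$. The coloured digraph maps to $U$, so it is $\mathcal F$-free. Thus $X$ has a solution if and only if it has a good colouring.

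Assume that $X$ satisfies (a). We claim that $X$ has a good colouring if and only if each array of Lemma \ref{active} has a run. For a good colouring, (b) shows inductively that the values of the active wheels lie in $Q$ and form runs. Conversely, give the active wheels the values of runs, and all other wheels the value $*$. An inactive non-orphan has an inactive parent, so (b) holds. By Lemma \ref{wheel}(ii), these values come from a colouring.

We can therefore solve $\Dec(\Gamma)$ by checking (a), computing the arrays, and asking at most one question to $L$ for each of them, according to Lemma \ref{array}.

For the other reduction, let $x\in\{0,1\}^*$ and $p=p(|x|)$. Consider the triangular lattice on $\Z^2$ with the directions
\[
d_0=(1,0),\qquad d_1=(0,1),\qquad d_2=(-1,1),\qquad d_{k+3}=-d_k.
\]
Let $X$ be its restriction to $[-1,p+1]^2$, with both arcs for every edge. Give $(i,t)$ the position $i+3t$, so that a step in direction $d_k$ adds $3^k$. Give the points of $[0,p]^2$ the types of the array with bottom row $x\sharp\cdots\sharp$. The wheels of $X$ are exactly the hexagons around these points. They are all active and form this array. By Lemma \ref{array}, $X$ has a solution if and only if $x\in L$.

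Finally, if $\PP\neq\NP$, there is a problem in $\NP\setminus\PP$ which is not $\NP$-hard under Turing reductions, by Ladner's theorem \cite{Lad}.
\end{proof}

\begin{rem}~
\begin{itemize}
\item[(i)] The proof of Theorem \ref{universal} does not control the number of solutions. We do not know whether every $\Cnt(\Gamma)$ is in $\FP$ or $\SP$-complete. By Theorem \ref{main}, such a dichotomy cannot be effective, unless $\FP=\SP$.
\item[(ii)] Our languages have several relations. The results make no claim about the counting problem for a single symmetric matrix, which is the subject of \cite{CM,CMY,MCT}.
\end{itemize}
\end{rem}

\end{document}
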